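\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\dd}{i\partial\bar\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\proof}{\noindent{\sc Proof.} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1}:}

\title{On the $L^p$-cohomology and the conformal dimension\\
of a K\"ahler group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf R\'esum\'e.} Soit $\Gamma$ le groupe fondamental d'une vari\'et\'e
k\"ahl\'erienne compacte. Si $\Gamma$ est hyperbolique non
\'el\'ementaire et si son bord est de dimension conforme au plus $4$,
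alors $\Gamma$ est, \`a un noyau fini pr\`es, un r\'eseau cocompact de
$PU(1,1)$ ou de $PU(2,1)$.

Si $\Gamma$ est non moyennable et si $H^1(\Gamma,\ell^p\Gamma)\neq0$
pour un $p\in\,]1,4]$, alors $\Gamma$ est commensurable \`a un groupe de
surface. Si $\Gamma$ a la propri\'et\'e (T), toute action isom\'etrique
affine de $\Gamma$ sur un espace $L^p$, $1<p<4$, a un point fixe.

\medskip
{\bf Abstract.} Let $\Gamma$ be the fundamental group of a compact
K\"ahler manifold. We prove that if $\Gamma$ is non-elementary
hyperbolic and its boundary has conformal dimension at most $4$, then,
up to a finite kernel, $\Gamma$ is a cocompact lattice in $PU(1,1)$ or
in $PU(2,1)$.

We also prove two restrictions which need no hyperbolicity. If $\Gamma$
is non-amenable and $H^1(\Gamma,\ell^p\Gamma)\neq0$ for some $1<p\le4$,
then $\Gamma$ is commensurable with a surface group; the bound $4$ is
sharp. If $\Gamma$ has property (T), every affine isometric action of
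$\Gamma$ on an $L^p$ space, $1<p<4$, has a fixed point.

\section{Introduction.}

Our starting point is a theorem of Pardini and Tovena \cite{PT}. They
consider a smooth totally ramified abelian cover of a projective
manifold of dimension at least $2$, branched on ample and flexible
divisors, and they describe its fundamental group as a central extension
of that of the base by a finite group. Such covers change the variety a
great deal, but they leave the large scale geometry of the group
untouched. This leads to two questions. Which large scale geometries
occur among {\em K\"ahler groups}, the fundamental groups of compact
K\"ahler manifolds? And when does the geometry of the group force the
manifold to lie over a standard model?

The basic result in this direction is due to Gromov (\cite{Gr}, see also
\cite{ABR}): a K\"ahler group $\Gamma$ with non zero first
$\ell^2$-Betti number is commensurable with a surface group. However,
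$\ell^2$ coefficients see only a small part of the geometry. For
instance, a non-elementary hyperbolic group satisfies
\begin{equation}\label{nonzero}
H^1(\Gamma,\ell^p\Gamma)\neq0
\end{equation}
for every $p$ larger than the conformal dimension of its boundary
\cite{BP}. This dimension is $1$ for surface groups and $4$ for
cocompact lattices in $PU(2,1)$ \cite{Pa}.

Our main result (Thm.\ref{main}, Cor.\ref{confdim}) says that, up to
finite kernels, these two families are the only non-elementary
hyperbolic K\"ahler groups of conformal dimension at most $4$. Moreover,
any compact K\"ahler manifold with such a group maps holomorphically
onto the corresponding quotient of the disc or of the ball. Thus one
numerical quasi-isometry invariant characterizes the groups of
two-dimensional ball quotients. We assume no linear representation and
no curvature condition. The statement resembles the characterization of
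lattices in $SO(3,1)$ by Bonk and Kleiner \cite{BK}, but here the
conformal dimension need not be attained and nothing is assumed about
the topology of the boundary.

The exponent $4$ also plays a role for groups which are not hyperbolic.
For every measure preserving action of a K\"ahler group with a spectral
gap, a non zero class in degree one with $L^4$ coefficients gives one
with $L^2$ coefficients (Thm.\ref{L4}). So Gromov's theorem holds, for
non-amenable groups, under the hypothesis (\ref{nonzero}) for any
$1<p\le4$ (Cor.\ref{gromov}). It also follows that a K\"ahler group with
property (T) has the fixed point property on $L^p$ for $1<p<4$
(Cor.\ref{FLp}). For a general group with property (T) this is known for
$p<2+\varepsilon$, with $\varepsilon$ depending on the group
\cite{BFGM}. We do not know whether $4$ is optimal in Cor.\ref{FLp}.

The proofs rest on one integral identity. If $h$ is a harmonic function
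on the universal covering, we compare the form
$i\partial h\wedge\bar\partial h$ with the complex Hessian of the Green
potential $v$ of $|\partial h|^2$. The identity combines Siu's Bochner
formula \cite{Si} with the Hodge index theorem for forms which are not
closed, in the spirit of \cite{La} and \cite{FS}. When $dh\in L^4$, it
shows that $\partial h$ is holomorphic and that
\begin{equation}\label{siegel}
i\partial h\wedge\bar\partial h=-\dd v .
\end{equation}
When $dh\in L^{4+\varepsilon}$, the same holds approximately. A solution
of (\ref{siegel}) with $\partial h$ holomorphic and $v>0$ defines a
holomorphic map to the Siegel domain, so by rescaling we obtain a random
holomorphic map to the ball. This step borrows from the rescaling method
of several complex variables \cite{Fr} and from Patterson's construction
of conformal measures \cite{Pt}. Finally, we lift the geodesics of the
ball and use ergodic theory to prove that the map has compact generic
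fibres and is equivariant.

\section{A brief review of $L^p$-cohomology.}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension
$n$, with fundamental group $\Gamma$ and universal covering $Y$. We may
assume $n\ge2$, replacing $X$ by $X\times{\bf P}^1$ if necessary. Fix
$o\in Y$ and a bounded fundamental domain $\F\subset Y$. The letters
$c,C,C_k$ denote positive constants.

Put $dV=\omega^n/n!$ and $\Omega=\omega^{n-2}/(n-2)!$. Let $\Lambda$ be
the trace of $(1,1)$-forms and let $\Delta=\Lambda\dd$. For a
$(1,0)$-form $\alpha$ we have
$|\alpha|^2=\Lambda(i\alpha\wedge\bar\alpha)$. The Hodge--Riemann
relation for a $(1,1)$-form $\eta$ reads:
\begin{equation}\label{HR}
\Lambda\eta=0\quad\Longrightarrow\quad
\eta\wedge\bar\eta\wedge\Omega=-|\eta|^2dV .
\end{equation}

A {\em $\Gamma$-space} is a standard $\sigma$-finite measure space
$(Z,\mu)$ with a measure preserving action of $\Gamma$. It has a
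{\em spectral gap} if $L^2(Z)$ has no almost invariant vectors. We put
$M=(Y\times Z)/\Gamma$, with the measure $dV\,d\mu$. A {\em form on $M$}
is a $\Gamma$-invariant measurable family of smooth forms on the
{\em leaves} $Y\times\{z\}$. All derivatives are taken along the leaves.

Let $\A^p$ be the space of forms on $M$ whose covariant derivatives of
all orders $k\geq 0$ lie in $L^p(M)$. By the Sobolev embedding, these
are the smooth forms on $X$ with values in the flat bundle with fibre
$L^p(Z)$. If $Z=\Gamma$, then $M=Y$ and $\A^p\subset\A^q$ for $p\le q$;
in this case there is a spectral gap exactly when $\Gamma$ is
non-amenable. We use three standard facts.

\begin{itemize}
\item[a)] If $\eta\in\A^1$ has degree $2n-1$, then $\int_Md\eta=0$.
Indeed $\int_Z\eta\,d\mu$ is a smooth form on $X$.
\item[b)] $H^1(\Gamma,L^p(Z))$ is the space of closed $1$-forms in
$\A^p$, modulo the differentials of the functions in $\A^p$.
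\item[c)] The heat semigroup $e^{s\Delta}$ of $Y$ acts along the leaves.
It preserves positivity and integrals over $M$, and it contracts every
$L^p(M)$. If $Z$ has a spectral gap, its norm decays exponentially on
$L^2(M)$, hence on $L^p(M)$ for $1<p<\infty$ by interpolation. So the
Green operator $G=\int_0^\infty e^{s\Delta}ds$ is bounded on these
spaces and $\Delta Gf=-f$. By interior elliptic estimates, $G$ maps
functions in $\A^p$ to functions in $\A^p$.
\end{itemize}

We call a $(1,0)$-form $\alpha$ on $M$ a {\em harmonic differential} if
on each leaf $\alpha=\partial h$, with $h$ real and $\Delta h=0$. The
functions $h$ need not form an invariant family.

\begin{Lemma}\label{harm}
If $Z$ has a spectral gap, $1<p<\infty$ and $H^1(\Gamma,L^p(Z))\neq0$,
then $\A^p$ contains a non zero harmonic differential.
\end{Lemma}

\proof Let $\theta\in\A^p$ be a real closed $1$-form with non zero
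class. On each leaf $\theta=dh_0$, and $\Delta h_0$ is a well defined
function in $\A^p$. The form $\theta+dG(\Delta h_0)$ has the same class,
so it is not zero. Take its $(1,0)$ part. \qed

\begin{Lemma}\label{harnack}
Let $f\ge0$ be a smooth function on $Y$ such that
$u=Gf\not\equiv\infty$. Assume that
$\sup_{B(x,1)}|\nabla^kf|\le A_k\int_{B(x,2)}f$ for all $x$ and $k$.
Then
$$\int_{B(x,2)}f\le Cu(x),\qquad|\nabla^ku|\le C_ku,$$
with constants depending only on $(X,\omega)$ and on the sequence
$(A_k)$.
\end{Lemma}

\proof For times in $[1,2]$, the heat kernel has a positive lower bound
on pairs of points at distance at most $2$. This gives the first
inequality. Since $e^{\Delta}u\le u$, it also gives
$\int_{B(x,1)}u\le Cu(x)$. Now apply the interior estimates for
$\Delta u=-f$. \qed

Let $Z$ have a spectral gap and let $\alpha\in\A^p$, $p>2$, be a non
zero harmonic differential. We always discard the leaves on which
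$\alpha$ vanishes identically. The {\em potential} of $\alpha$ is the
positive function $v=G(|\alpha|^2)\in L^{p/2}(M)$. By elliptic
estimates,
$\sup_{B(x,1)}|\nabla^k\alpha|^2\le C_k\int_{B(x,2)}|\alpha|^2$. So
Lemma \ref{harnack} gives
\begin{equation}\label{bounds}
|\nabla^kv|\le C_kv,\qquad|\nabla^k\alpha|^2\le C_kv\qquad(k\ge0),
\end{equation}
with constants depending only on $(X,\omega)$.

The applications use the following three results.

\begin{itemize}
\item[(G)] (\cite{Gr}, \cite{ABR}) A non-amenable K\"ahler group with
$H^1(\Gamma,\ell^2\Gamma)\neq0$ is commensurable with a surface group.
This means that a subgroup of finite index maps, with finite kernel,
onto the fundamental group of a compact curve of genus at least $2$.
\item[(BP)] (\cite{BP}) Let $\Gamma$ be a non-elementary hyperbolic
group. Its {\em conformal dimension} ${\rm Confdim}\,\partial\Gamma$ is
the infimum of the Hausdorff dimensions of the Ahlfors regular metrics
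on $\partial\Gamma$ which are quasisymmetric to a visual metric. One has
$H^1(\Gamma,\ell^p\Gamma)\neq0$ for all
$p>{\rm Confdim}\,\partial\Gamma$, $p>1$.
\item[(MS)] (\cite{MS}, section 4) Let $\Gamma$ act by affine isometries
on the $L^p$ space of a standard measure space, and let $p<q<\infty$.
Then there are a $\Gamma$-space $Z$ and $f\in L^\infty(Z)$ such that
$\|\gamma f-f\|_q^q=\|\gamma\cdot0\|_p^p$ for all $\gamma\in\Gamma$.
\end{itemize}

\section{Harmonic differentials of class $L^4$.}

\begin{Lemma}\label{identity}
Let $0\le\varepsilon\le1$. Let $T$ be a real $(1,1)$-form on $M$ with
$T\wedge T=0$, and let $u\in L^{2+\varepsilon}(M)$ be a positive
function with $\Delta u=-\Lambda T$. Assume that
$|\nabla^kT|+|\nabla^ku|\le C_ku$ for all $k$. Then
\begin{multline}\label{id}
\int_Mu^\varepsilon|T+\dd u|^2
+\frac2{1+\varepsilon}\int_Mu^{1+\varepsilon}\,\dd T\wedge\Omega\\
=\varepsilon\int_Mu^{\varepsilon-1}\,i\partial u\wedge\bar\partial u
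\wedge(2T+\dd u)\wedge\Omega .
\end{multline}
\end{Lemma}

\proof The form $T+\dd u$ has trace zero. By (\ref{HR}) and
$T\wedge T=0$,
$$-u^\varepsilon|T+\dd u|^2dV
=u^\varepsilon\,\dd u\wedge(2T+\dd u)\wedge\Omega .$$
On the right hand side we substitute
$$u^\varepsilon\,\dd u=\frac1{1+\varepsilon}\,\dd(u^{1+\varepsilon})
-\varepsilon u^{\varepsilon-1}\,i\partial u\wedge\bar\partial u,$$
and we integrate the first term by parts twice. All the forms to which
Stokes' formula is applied are bounded, together with each of their
derivatives, by multiples of $u^{2+\varepsilon}$. So they belong to
$\A^1$. \qed

\begin{Proposition}\label{estimate}
Let $Z$ have a spectral gap and let $0\le\varepsilon\le1$. Let
$\alpha\in\A^{4+2\varepsilon}$ be a non zero harmonic differential, with
potential $v$. Then
\begin{equation}\label{est}
\int_Mv^\varepsilon|i\alpha\wedge\bar\alpha+\dd v|^2
+\int_Mv^{1+\varepsilon}|d\alpha|^2
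\le C\varepsilon\int_Mv^{2+\varepsilon},
\end{equation}
where $C$ depends only on $(X,\omega)$.
\end{Proposition}

\proof On a leaf write $\alpha=\partial h$ and $H=\dd h$, so that
$\Lambda H=0$ and $d\alpha=iH$. The form $T=i\alpha\wedge\bar\alpha$
equals $\dd(h^2/2)-hH$. Hence
$$\dd T\wedge\Omega=-H\wedge H\wedge\Omega=|d\alpha|^2dV .$$
Apply Lemma \ref{identity} with $u=v$, and estimate the right hand side
of (\ref{id}) by (\ref{bounds}). \qed

\begin{Theorem}\label{L4}
Let $\Gamma$ be a K\"ahler group and let $Z$ be a $\Gamma$-space with a
spectral gap. Assume that $H^1(\Gamma,L^4(Z))\neq0$, or just that $\A^4$
contains a non zero harmonic differential. Then
$H^1(\Gamma,L^q(Z))\neq0$ for all $1<q<\infty$.
\end{Theorem}

\proof Let $\alpha\in\A^4$ be a non zero harmonic differential, with
potential $v$, and put $\Theta=i\alpha\wedge\bar\alpha$. By
Prop.\ref{estimate} with $\varepsilon=0$,
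\begin{equation}\label{exact}
d\alpha=0,\qquad\dd v=-\Theta .
\end{equation}
Apply Stokes' formula to
$\frac v{1+v}\,i\bar\partial v\wedge\Theta\wedge\Omega\in\A^1$. Since
$\Theta\wedge\Theta=0$, we get
$$\int_M(1+v)^{-2}\,i\partial v\wedge\bar\partial v\wedge\Theta
\wedge\Omega=0 .$$
The integrand is a positive multiple of $|\partial v\wedge\alpha|^2$.
Therefore $\partial v\wedge\alpha=0$.

Choose a smooth function $\kappa\ge0$, with compact support in
$(0,\infty)$, such that $\eta=\kappa(v)\alpha$ is not zero. Then
$\partial\eta=0$. The derivatives of $\eta$ are bounded by
(\ref{bounds}), and they vanish outside a set of finite measure because
$v\in L^2(M)$. So $\eta\in\A^q$ for every $q$. Put
$$u=G(\Lambda\,i\bar\partial\eta),\qquad\beta=\eta-\partial u .$$
Both belong to $\A^q$ for all $1<q<\infty$. The form $d\beta$ has type
$(1,1)$ and trace zero, hence
$$\int_M|d\beta|^2=-\int_Md\beta\wedge d\bar\beta\wedge\Omega=0 .$$
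So $\beta$ is closed. Since $u\in\A^{4/3}$ and $\alpha\in\A^4$ is
closed, Stokes' formula gives
$\int_M\partial u\wedge\bar\alpha\wedge\omega^{n-1}=0$. It follows that
$$\int_Mi\beta\wedge\bar\alpha\wedge\frac{\omega^{n-1}}{(n-1)!}
=\int_M\kappa(v)|\alpha|^2>0,$$
and $\beta\neq0$. Finally, suppose that $\beta=df$ with $f\in\A^q$. Then
$f\bar\beta\in\A^1$, and Stokes' formula gives
$\int_Mi\beta\wedge\bar\beta\wedge\omega^{n-1}=0$, a contradiction. \qed

\begin{Corollary}\label{gromov}
Let $\Gamma$ be a non-amenable K\"ahler group. If
$H^1(\Gamma,\ell^p\Gamma)\neq0$ for some $1<p\le4$, then $\Gamma$ is
commensurable with a surface group.
\end{Corollary}

\proof Take $Z=\Gamma$. Lemma \ref{harm} gives a non zero harmonic
differential in $\A^p\subset\A^4$. Apply Thm.\ref{L4} with $q=2$, and
then (G). \qed

By (BP), torsion free cocompact lattices in $PU(2,1)$ show that the
Corollary fails for every $p>4$.

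\begin{Corollary}\label{FLp}
Let $\Gamma$ be a K\"ahler group with property (T), and let $1<p<4$.
Every affine isometric action of $\Gamma$ on the $L^p$ space of a
standard measure space has a fixed point.
\end{Corollary}

\proof Since $L^p$ is uniformly convex, it is enough to find a bounded
orbit. By (MS) with $q=4$, we must show that a cocycle of the form
$b(\gamma)=\gamma f-f\in L^4(Z)$, with $f\in L^\infty(Z)$, is bounded.
Write $Z=Z_1\sqcup Z_2$, where $Z_1$ is an increasing union of invariant
sets of finite measure and $Z_2$ contains no invariant set of finite
positive measure.

The space $L^2(Z_2)$ has no non zero invariant vector. By property (T),
$Z_2$ has a spectral gap and $H^1(\Gamma,L^2(Z_2))=0$ (see \cite{BHV}).
By Thm.\ref{L4}, the restriction of $b$ to $Z_2$ is a coboundary, so it
is bounded.

Let $A\subset Z_1$ be invariant and of finite measure. Let $Q$ be the
averaging operator over a finite symmetric generating set $\Sigma$
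containing $1$, and let $P$ be the conditional expectation on the
invariant functions on $A$. The operator $Q^m-P$ has norm at most $2$ on
$L^\infty(A)$ and at most $\theta^m$ on $L^2(A)$, where $\theta<1$
depends only on $(\Gamma,\Sigma)$. So its norm on $L^4(A)$ is at most
$1/2$ for some $m$ independent of $A$. From
$f-Pf=(f-Q^mf)+(Q^m-P)(f-Pf)$ we get
$$\|b(\gamma)\|_{L^4(A)}\le2\|f-Pf\|_{L^4(A)}
\le4m\max_{s\in\Sigma}\|b(s)\|_4 .$$
Letting $A$ increase to $Z_1$ completes the proof. \qed

\section{Maps of the universal covering to the ball.}

From now on $\Gamma$ is a non-elementary hyperbolic group. Then $Y$ is a
Gromov hyperbolic space, and the compact space
$\overline Y=Y\cup\partial\Gamma$ carries no $\Gamma$-invariant
probability measure. It follows that a $\Gamma$-space $Z$ with an
equivariant map to $\overline Y$ has a spectral gap. Indeed, if $f_j$
were almost invariant unit vectors, any limit of the images of
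$|f_j|^2\mu$ would be an invariant probability measure.

Given constants $C_k$, let $\K$ be the set of triples
$z=(v,\alpha,\xi)$, where $\xi\in\overline Y$, $v$ is a positive
function on $Y$ with $v(o)=1$, $\alpha$ is a $(1,0)$-form on $Y$, and
(\ref{bounds}) holds. With the topology of smooth convergence on compact
sets, $\K$ is compact and metrizable. We write $v_z,\alpha_z,\xi_z$ for
the components of $z$. A pair with $v(o)\neq1$ is {\em normalized} by
the scaling
\begin{equation}\label{scaling}
(v,\alpha)\mapsto(\lambda v,\sqrt\lambda\,\alpha),\qquad\lambda>0 .
\end{equation}
The group $\Gamma$ acts continuously on $\K$, by translation followed by
normalization. Thus $v_{\gamma z}(\gamma x)=v_z(x)/v_z(\gamma^{-1}o)$.

\begin{Definition}
A probability measure $\mu$ on $\K$ is {\rm conformal of dimension} $q$
if, for all continuous $F$ and all $\gamma\in\Gamma$,
\begin{equation}\label{conformal}
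\int F(\gamma z)\,v_z(\gamma^{-1}o)^q\,d\mu(z)=\int F\,d\mu .
\end{equation}
\end{Definition}

Such a measure is quasi-invariant, and $v_z(x)^q\,dV(x)\,d\mu(z)$ is a
$\Gamma$-invariant measure on $Y\times\K$.

In the next Lemma, $e=e(v,\alpha)$ denotes the function
$$e=v^{-2}|i\alpha\wedge\bar\alpha+\dd v|^2+v^{-1}|d\alpha|^2 .$$
It is unchanged by (\ref{scaling}), and it vanishes identically exactly
when (\ref{exact}) holds.

\begin{Lemma}\label{zoom}
Let $Z_j$ be $\Gamma$-spaces with equivariant maps to $\overline Y$. On
the corresponding spaces $M_j$, let $(v_j,\alpha_j)$ be pairs with
$v_j>0$ which satisfy (\ref{bounds}) with constants independent of $j$.
Assume that $v_j\in L^{q_j}(M_j)$, that $q_j\to q$, and that
$$\int_{M_j}e(v_j,\alpha_j)\,v_j^{q_j}\Big/\int_{M_j}v_j^{q_j}
\longrightarrow0 .$$
Then $\K$ carries a conformal measure of dimension $q$ for which, almost
surely, (\ref{exact}) holds and $v$ is not constant.
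\end{Lemma}

\proof Restriction to a leaf and normalization define an equivariant map
$Z_j\to\K$. Let $\mu_j$ be the image of the probability measure on $Z_j$
with density proportional to $v_j(o,\cdot)^{q_j}$. Since the measure of
$Z_j$ is invariant, $\mu_j$ is conformal of dimension $q_j$. The
integrands in (\ref{conformal}) are continuous, so any weak limit $\mu$
is conformal of dimension $q$.

By (\ref{bounds}), $v_j(x,\cdot)$ and $v_j(o,\cdot)$ are uniformly
comparable for $x\in\F$. So the continuous function
$z\mapsto\int_\F e(v_z,\alpha_z)\,dV$ has $\mu$-integral zero. By
quasi-invariance, $e$ vanishes almost surely on all of $Y$.

The set where $v$ is constant is invariant, and the restriction of $\mu$
to it is an invariant measure by (\ref{conformal}). Its image in
$\overline Y$ must be zero. \qed

We use the following models of the ball ${\bf B}^r$, each with a height
function $t$:
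$$D_1=\{w\in{\bf C}:\ t={\rm Im}\,w>0\},\qquad
D_2=\{(\zeta,w)\in{\bf C}^2:\ t={\rm Im}\,w-|\zeta|^2>0\}.$$
Let $S$ be the group of automorphisms of $D_2$ generated by the
dilations $(\zeta,w)\mapsto(\sqrt\lambda\,\zeta,\lambda w)$ and by the
translations
$$(\zeta,w)\mapsto(\zeta+c,\ w+2i\bar c\zeta+i|c|^2+s),\qquad
c\in{\bf C},\ s\in{\bf R}.$$
For $D_1$ we define $S$ in the same way, omitting $\zeta$ and $c$. In
both cases $S$ acts simply transitively.

\begin{Proposition}\label{family}
Assume that $H^1(\Gamma,\ell^p\Gamma)\neq0$ for all $p>4$. Then there
are $r\in\{1,2\}$, a conformal measure $\mu$ of dimension $r$ on a
suitable space $\K$, and a measurable family of holomorphic maps
$\Phi_z:Y\to D_r$ such that, for almost every $z$, the map $\Phi_z$ has
generic rank $r$ and
\begin{equation}\label{cocycle}
t\circ\Phi_z=v_z,\qquad
\Phi_{\gamma z}\circ\gamma\in S\circ\Phi_z\quad
\mbox{for all }\gamma\in\Gamma .
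\end{equation}
\end{Proposition}

\proof Let $\varepsilon_j\downarrow0$. Take $Z_j=\Gamma$, mapped to
$\overline Y$ by $\gamma\mapsto\gamma o$. By Lemma \ref{harm}, there are
non zero harmonic differentials $\alpha_j\in\A^{4+2\varepsilon_j}$. By
Prop.\ref{estimate}, Lemma \ref{zoom} applies to them and to their
potentials, with $q_j=2+\varepsilon_j$. Let $\mu$ be the resulting
measure of dimension $2$.

The invariant set $N=\{\alpha\equiv0\}$ is null. Indeed $v_z$ is
pluriharmonic for almost every $z\in N$, so the function
$x\mapsto\int_Nv_z(x)^2d\mu$ has Laplacian
$2\int_N|\partial v_z|^2d\mu\ge0$. This function descends to $X$ by
(\ref{conformal}), so its Laplacian vanishes. But $v_z$ is almost surely
not constant.

\step{I} suppose that the invariant set
$\{\alpha\wedge\partial v\not\equiv0\}$ has positive measure. We
restrict $\mu$ to it and normalize. Since $Y$ is simply connected,
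$\alpha=d\zeta$ with $\zeta$ holomorphic. By (\ref{exact}), the function
$v+|\zeta|^2$ is pluriharmonic, so it equals ${\rm Im}\,w$ with $w$
holomorphic. Set $\Phi_z=(\zeta,w)$, with $\zeta(o)=0$ and
${\rm Re}\,w(o)=0$. Another choice of the constants of integration
changes $\Phi_z$ by a translation, and (\ref{scaling}) changes it by a
dilation. This proves (\ref{cocycle}). The generic rank is $2$ because
$d\zeta\wedge dw=2i\,\alpha\wedge\partial v$.

\step{II} suppose now that $\alpha\wedge\partial v\equiv0$ almost
surely. We rescale a second time. Let $Z$ be the space of the triples
$(\lambda v_z,\sqrt\lambda\,\alpha_z,\xi_z)$, with $z\in\K$ and
$\lambda>0$, and give it the measure $\lambda^{-3}d\lambda\,d\mu(z)$. By
(\ref{conformal}), this measure is invariant under the action of
$\Gamma$ by translation. The $\Gamma$-space $Z$ maps to $\overline Y$,
so it has a spectral gap. On the corresponding $M$ we have a
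tautological pair $(v,\alpha)$, and for every function $g\ge0$
$$\int_Mg(v)=C\int_0^\infty g(\lambda)\lambda^{-3}d\lambda .$$
Put
$$T=\frac{v^2}{1+v^3}\;i\alpha\wedge\bar\alpha,\qquad u=G(\Lambda T).$$
The form $T$ is closed, because $d\alpha=0$ and
$\alpha\wedge\partial v=0$. By (\ref{bounds}) we have
$\Lambda T\le Cv^3/(1+v^3)$, so $\Lambda T\in L^1(M)\cap L^\infty(M)$.
Thus $u$ is positive and belongs to $L^q(M)$ for $1<q<\infty$.

The factor $v^2/(1+v^3)$ has each derivative bounded by a multiple of
itself, and $\alpha$ is holomorphic. Hence
$\sup_{B(x,1)}|\nabla^kT|\le C_k\int_{B(x,2)}\Lambda T$, and Lemma
\ref{harnack} gives $|\nabla^kT|+|\nabla^ku|\le C_ku$. By Lemma
\ref{identity} with $\varepsilon=0$, we have $\dd u=-T$. Therefore
$e(u,0)=(\Lambda T/u)^2\le C\,\Lambda T/u$, and H\"older's inequality
gives
$$\int_Me(u,0)\,u^q\Big/\int_Mu^q\le C\,\|\Lambda T\|_q/\|u\|_q .$$
The heat semigroup preserves integrals, so $\int_Mu=\infty$. By Fatou's
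lemma, $\|u\|_q\to\infty$ as $q\downarrow1$, while $\|\Lambda T\|_q$
stays bounded.

So Lemma \ref{zoom} applies to the pair $(u,0)$, with $q_j\downarrow1$.
The limit measure has dimension $1$ and is carried by the triples in
which $\alpha=0$ and $v$ is pluriharmonic and not constant. Define
$\Phi_z=w:Y\to D_1$ by ${\rm Im}\,w=v_z$ and ${\rm Re}\,w(o)=0$. \qed

\section{Hyperbolic K\"ahler groups of conformal dimension at most $4$.}

We fix a family $(r,\mu,\Phi_z)$ as in Prop.\ref{family}, and we write
$D=D_r$ and $M=(Y\times\K)/\Gamma$. Before stating the main theorem we
construct some flows on $M$.

Identify $D$ with $S$ by means of a base point of height $1$. The
Bergman metric and the complex structure $I$ of $D$ are left invariant.
If ${\rm vol}_D$ is the Bergman volume, then $db=t^r{\rm vol}_D$ is a
right Haar measure. Indeed, in the coordinates $(\zeta,{\rm Re}\,w,t)$
it is a multiple of the Lebesgue measure divided by $t$.

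Define the Jacobian $J$ by
$\Phi_z^*{\rm vol}_D\wedge\omega^{n-r}/(n-r)!=J\,dV$. By
(\ref{cocycle}), $J$ is a function on $M$, and it is positive almost
everywhere. By the Schwarz lemma, $|d\Phi_z|\le C$. So
$$\nu=v^rJ\,dV\,d\mu$$
is a finite measure on $M$. Let $\sigma_b$ be the volume measure on the
regular part of the fibre $\Phi_z^{-1}(b)$; it is the counting measure
if $n=r$. The coarea formula gives
\begin{equation}\label{coarea}
v_z^rJ\,dV=\int_D\sigma_b\,db .
\end{equation}
On the set of triples $(x,y,z)$ with $\Phi_z(x)=\Phi_z(y)$, the measure
$\int\!\!\int\sigma_b\otimes\sigma_b\,db\,d\mu$ is $\Gamma$-invariant
and symmetric in $x,y$. Hence every $\Gamma$-invariant function $F\ge0$
on this set satisfies
\begin{equation}\label{transport}
\int_M\int F(x,y,z)\,d\sigma_{\Phi_z(x)}(y)\,d\nu
=\int_M\int F(y,x,z)\,d\sigma_{\Phi_z(x)}(y)\,d\nu .
\end{equation}

Let $E$ be a left invariant vector field on $D$; its flow is
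$b\mapsto b\exp(sE)$. On the set $\{J>0\}$, let $V_E$ be the lift of $E$
which is orthogonal to the fibres of $\Phi_z$. By (\ref{cocycle}), $V_E$
is a vector field along the leaves of $M$.

\begin{Lemma}\label{flow}
One has $|V_E|\in L^1(\nu)$. The flow of $V_E$ is defined for all times
at almost every point. It preserves $\nu$ and the volume along the
fibres. For almost every $(b,z)$, the curve $b\exp({\bf R}E)$ contains
no critical value of $\Phi_z$.
\end{Lemma}

\proof Since $d\Phi_z$ is bounded, so is $|V_E|J$. This gives the first
assertion. The fibres are complex submanifolds, so the contraction
$\iota_{V_E}\omega$ vanishes on them. By Cartan's formula, the local
flow preserves the restriction of $\omega$ to the fibres. By
(\ref{coarea}) and the right invariance of $db$, it preserves $\nu$.

The critical values of $\Phi_z$ lie in a countable union of submanifolds
of real codimension at least $2$. So the curves $b\exp({\bf R}E)$ which
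meet them fill a null set.

By the invariance of $\nu$, the length of the part of a trajectory which
exists in the time interval $[-\tau,\tau]$ has integral at most
$2\tau\int|V_E|d\nu$. So it is finite almost everywhere. If such a
trajectory stopped in finite time, it would converge to a point of $Y$
lying over $b\exp({\bf R}E)$. Almost surely this point is regular, and
the trajectory continues. \qed

\begin{Theorem}\label{main}
Let $X$ be a compact connected K\"ahler manifold whose fundamental group
$\Gamma$ is non-elementary hyperbolic. Assume that
$H^1(\Gamma,\ell^p\Gamma)\neq0$ for all $p>4$. Then, for $r=1$ or $r=2$,
there is a homomorphism $\rho:\Gamma\to PU(r,1)$ with finite kernel,
whose image is a cocompact lattice. Moreover, there is a surjective
$\rho$-equivariant holomorphic map from the universal covering of $X$ to
${\bf B}^r$.
\end{Theorem}

\proof We show in four steps that almost every map $\Phi_z$ of
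Prop.\ref{family} has the required properties.

\step{I} almost every fibre is compact.

Let $E_0$ be the left invariant field whose flow $b\mapsto b_s$ fixes
$\zeta$ and ${\rm Re}\,w$ and multiplies $t$ by $e^s$. For a typical
point $(x,z)$, let $x_s$ be the trajectory of $V_{E_0}$ with $x_0=x$.
Since $v_z(x_s)=e^sv_z(x)$ and $|\nabla\log v_z|\le C$, we have
\begin{equation}\label{speed}
d(x_s,x_{s'})\ge c|s-s'| .
\end{equation}
By Lemma \ref{flow} and Birkhoff's theorem, the length of the trajectory
between the times $0$ and $s$, divided by $|s|$, has finite limits as
$s\to\pm\infty$. In particular, its length between the times $j$ and
$j+1$ is $o(|j|)$.

We first study the ends of the trajectory, as one does for random walks
(cf.\ \cite{Ka}). The Gromov products based at $x$ satisfy
$(x_j|x_{j+1})\ge c|j|-o(|j|)$. Summing the visual distances between
consecutive points, we see that $x_s$ converges to points
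$\xi^\pm\in\partial\Gamma$ as $s\to\pm\infty$, and that
$(x_{\pm j}|\xi^\pm)\ge cj/2$ for large $j$.

We claim that $\xi^+\neq\xi^-$. Otherwise $(x_j|x_{-j})\ge cj/3$ for
large $j$, so the points at distance $cj/3$ from $x$ on the geodesics
$[x,x_j]$ and $[x,x_{-j}]$ are at bounded distance from each other. A
geodesic lies within distance $O(\log j)$ of any path of length $O(j)$
with the same endpoints (\cite{BH}, III.H.1.6). So there are
$s'\le0\le s$ with $d(x_s,x_{s'})=O(\log j)$ and $d(x,x_s)\ge cj/4$. By
(\ref{speed}), $s=O(\log j)$. Then $d(x,x_s)=O(\log j)$, a
contradiction.

Next we claim that $\xi_z\in\{\xi^+,\xi^-\}$ almost everywhere. Where
this fails, the triple $(\xi^-,\xi^+,\xi_z)$ determines equivariantly a
non empty bounded subset of $Y$. It is $\{\xi_z\}$ if $\xi_z\in Y$, and
the set of approximate centres of the ideal triangle otherwise. This
subset does not change along the trajectory. Its distance from $x$ is a
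finite function on a flow invariant subset of $M$, and it tends to
infinity along the flow. By Poincar\'e recurrence, that subset is null.

For an integer $R$, let $Q_R\subset M$ be the set where $J\ge1/R$ and
$x$ is within distance $R$ of a geodesic from $\xi^-$ to $\xi^+$. Let
$A_R^+$ be the set defined by the three conditions:
$$\xi^+=\xi_z,\qquad\limsup_{s\to+\infty}\frac{d(x,x_s)}s\le R,\qquad
\liminf_{\tau\to\infty}\frac1\tau\int_0^\tau1_{Q_R}(x_s,z)\,ds
\ge\frac1R .$$
Define $A_R^-$ in the same way for negative times. The sets $Q_R$
increase to a set of full measure. By Birkhoff's theorem, the sets
$A_R^\pm$ cover $M$ up to a null set.

Now fix $z$ and $b$, and regard these sets as subsets of $Y$. We show
that $\sigma_b(A_R^+)$ is finite. The point is that all the trajectories
starting in $A_R^+$ go to the same point $\xi_z$. Choose a geodesic ray
from $o$ to $\xi_z$. Let $U_\tau$ be the set of points of $B(o,2R\tau)$
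within distance $R+C$ of this ray, where $C$ depends only on the
hyperbolicity constant. Geodesics with the same endpoint are eventually
$C$-close. So for each $x\in A_R^+$ there is $s_0$ such that
$x_s\in U_\tau$ whenever $s_0\le s\le\tau$ and $x_s\in Q_R$. The flow
preserves the volume along the fibres, and Fatou's lemma gives
\begin{equation}\label{count}
\frac1R\,\sigma_b(A_R^+)\le\liminf_{\tau\to\infty}\frac1\tau
\int_0^\tau\sigma_{b_s}(Q_R\cap U_\tau)\,ds .
\end{equation}

Take a point $y\in Q_R$, and identify $D$ with ${\bf B}^r$ so that
$\Phi_z(y)=0$. The Cauchy estimates and the bound $J(y)\ge1/R$ show that
$\Phi_z$ is a submersion with uniform bounds on $B(y,\delta_R)$, for
some $0<\delta_R\le1$ depending only on $R$ and $(X,\omega)$. For
$\delta_R$ small, every fibre has volume at most $C_R$ in this ball.
Moreover, the times $s$ for which the fibre over $b_s$ meets the ball
lie in an interval of bounded length, because $\log v_z$ is Lipschitz.
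The set $Q_R\cap U_\tau$ is covered by $O(\tau)$ such balls. So the
right hand side of (\ref{count}) is finite. The same argument applies to
$A_R^-$.

Let $A$ be one of the sets $A_R^\pm$. In (\ref{transport}) take
$F(x,y,z)=1_A(y)/\sigma_b(A)$, where $b=\Phi_z(x)$, with $F=0$ if
$\sigma_b(A)=0$. We have $0<\sigma_b(A)<\infty$ almost everywhere on
$A$, and we obtain
$$\int_A\frac{\sigma_b(Y)}{\sigma_b(A)}\,d\nu\le\nu(M).$$
Hence almost every fibre is smooth and has finite volume.

By Lelong's inequality, a closed complex submanifold of $Y$ has volume
at least $c$ in each unit ball centred on it. So almost every fibre is
compact. Each of its connected components has volume at least $c$, and
diameter bounded in terms of its volume.

\step{II} the trace of a bounded holomorphic function is holomorphic.

Fix a left invariant field $E$ and a typical $(b,z)$, and let $W$ be a
component of the fibre over $b$. As long as the flow of $V_E$ is defined
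on all of $W$, it carries $W$ to components of fibres with the same
volume, hence with bounded diameter. Some point of $W$ has a complete
trajectory, and $b\exp({\bf R}E)$ contains no critical value. So the
flow is defined on all of $W$ for all times. The same holds for $-E$.
Therefore, for each $s$ and almost every $(b,z)$, the flow gives a
volume preserving bijection between the components over $b$ and those
over $b\exp(sE)$.

It follows that, for almost every $z$, the number $N$ of components and
the total volume of the fibre over $b$ are almost everywhere independent
of $b$. In particular $N\ge1$, and $\Phi_z(Y)$ has full measure in $D$.

Let $m_E(b,z)$ be the mean value of $|V_E|$ on the fibre. By
(\ref{transport}),
$\int_Mm_E(\Phi_z(x),z)\,d\nu=\int_M|V_E|\,d\nu<\infty$. By Lemma
\ref{flow}, the first integral does not change if $\Phi_z(x)$ is
replaced by $\Phi_z(x)a$, for any $a\in S$; recall that every element of
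$S$ is an exponential. Integrating over $a$ in compact sets, we see that
$m_E(\cdot,z)\in L^1_{loc}(D)$ for almost every $z$.

From now on we fix a typical $z$, for which these statements hold for
all $E$ in a basis of the form $E_1,IE_1,\dots,E_r,IE_r$, and we write
$\Phi=\Phi_z$. A bounded holomorphic function $f$ on $Y$ has bounded
differential and is constant on each compact component $W$ of a fibre.
For almost every $b$, summing over the components over $b$, put
$${\rm Tr}f(b)=\sum_Wf(W),\qquad
g_E(b)=\sum_W\frac1{\sigma_b(W)}\int_Wdf(V_E)\,d\sigma_b .$$
The function ${\rm Tr}f$ is bounded, and $g_E$ is locally integrable
because $|g_E|\le Cm_E$. Following the components along the flow, we
find, for almost every $(b,s)$,
$${\rm Tr}f(b\exp(sE))-{\rm Tr}f(b)=\int_0^sg_E(b\exp(s'E))\,ds' .$$
So $E({\rm Tr}f)=g_E$ in the sense of distributions. The lift
$E\mapsto V_E$ is complex linear and $f$ is holomorphic, hence
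$g_{IE}=ig_E$. Thus ${\rm Tr}f$ satisfies the Cauchy--Riemann equations,
and it agrees almost everywhere with a bounded holomorphic function on
$D$.

\step{III} every bounded holomorphic function $f$ on $Y$ factors through
$\Phi$.

Apply Step II to the powers of $f$. By Newton's identities, there is a
monic polynomial $\Pi(T,b)$ of degree $N$ in $T$, with bounded
holomorphic coefficients, such that
\begin{equation}\label{poly}
\Pi(T,b)=\prod_W(T-f(W))\qquad\mbox{for almost every }b .
\end{equation}
By continuity, $\Pi(f(y),\Phi(y))=0$ for all $y\in Y$.

As $s\to-\infty$, the geodesic $b_s$ tends to a boundary point of $D$. A
bounded holomorphic function on the ball has admissible limits at almost
every boundary point, and it vanishes if these limits do (\cite{Ru},
ch.\ 5). So, for almost every $b$, there is a monic polynomial
$\Pi_\infty(T)$ with the following property: the coefficients of $\Pi$
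converge to those of $\Pi_\infty$ as $s\to-\infty$, uniformly on the
balls of any fixed Bergman radius centred at $b_s$.

The diameter in $Y$ of the whole fibre through a point is a measurable
function on $M$, finite almost everywhere by Step I. Apply Birkhoff's
theorem to its sublevel sets. Since $z$ is typical, for almost every $x$
there is $R$ such that the fibre through $x_s$ has diameter less than
$R$ for a set of negative times of positive density. Put $b=\Phi(x)$. We
can choose such times $s_j\to-\infty$ so that (\ref{poly}) holds at each
$b_{s_j}$.

Since $\Phi$ is Lipschitz, $\Pi_\infty(f)$ tends to zero uniformly on
the balls $B(x_{s_j},R)$. These balls are connected and $\Pi_\infty$ has
finitely many roots, so the oscillation of $f$ on them tends to zero.
Each ball contains the whole fibre over $b_{s_j}$. By (\ref{poly}), all
the roots of $\Pi_\infty$ are therefore equal.

Put $F={\rm Tr}f/N$. We have shown that the coefficients of
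$\Pi(T,b)-(T-F(b))^N$ have boundary values zero almost everywhere. So
they vanish, and $f=F\circ\Phi$.

\step{IV} we construct $\rho$.

Identify $D$ with ${\bf B}^r$ and apply Step III to the components of
$\Phi\circ\gamma$, for $\gamma\in\Gamma$. We get a holomorphic map
$\rho(\gamma)$ on ${\bf B}^r$ with
$\Phi\circ\gamma=\rho(\gamma)\circ\Phi$. Since $\Phi(Y)$ is dense,
$\rho(\gamma)$ takes values in the closed ball. It is not constant, so
it takes values in the open ball. Density also gives
$\rho(\gamma\gamma')=\rho(\gamma)\rho(\gamma')$ and $\rho(1)={\rm id}$.
So $\rho$ is a homomorphism to ${\rm Aut}({\bf B}^r)=PU(r,1)$.

Let $B\subset{\bf B}^r$ be compact. Almost all fibres have the same
finite volume, so $\int_{\Phi^{-1}(B)}J\,dV<\infty$. On the other hand,
$J(\cdot,z)$ is now $\Gamma$-invariant and $\int_\F J\,dV>0$. Hence only
finitely many $\gamma$ satisfy $\rho(\gamma)\Phi(\F)\subset B$. It
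follows that $\rho$ has finite kernel and discrete image.

Finally, $\Phi(Y)=\rho(\Gamma)\Phi(\overline\F)$ is closed, because the
action is proper, and it is dense. So $\Phi$ is surjective and
$\rho(\Gamma)$ is cocompact. \qed

\begin{Corollary}\label{confdim}
Let $\Gamma$ be a non-elementary hyperbolic K\"ahler group. Exactly one
of the following holds:
\begin{itemize}
\item[a)] ${\rm Confdim}\,\partial\Gamma=1$, and the quotient of
$\Gamma$ by a finite normal subgroup is a cocompact lattice in
$PU(1,1)$;
\item[b)] ${\rm Confdim}\,\partial\Gamma=4$, and the quotient of
$\Gamma$ by a finite normal subgroup is a cocompact lattice in
$PU(2,1)$;
\item[c)] ${\rm Confdim}\,\partial\Gamma>4$.
\end{itemize}
\end{Corollary}

\proof If ${\rm Confdim}\,\partial\Gamma\le4$, then Thm.\ref{main}
applies, by (BP). So $\Gamma$ is quasi-isometric to ${\bf B}^1$ or to
${\bf B}^2$, whose boundaries have conformal dimension $1$ and $4$
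respectively \cite{Pa}. \qed

\begin{Remark}{\rm
In Thm.\ref{main} the kernel of $\rho$ may be non trivial and the
equivariant map may be ramified, even when $n=r=2$. Let $B$ be a smooth
compact quotient of ${\bf B}^2$ and let $H$ be a very ample divisor on
$B$. Let $X\to B$ be a $({\bf Z}/2{\bf Z})^2$-cover branched on three
general members of $|2H|$, one for each subgroup of order $2$. By
\cite{PT}, Prop.3.2, there is a central extension
$$0\to{\bf Z}/2{\bf Z}\to\pi_1(X)\to\pi_1(B)\to1 .$$
So $\pi_1(X)$ is hyperbolic, of conformal dimension $4$. Its centre is
not trivial, hence it is not itself a lattice in $PU(2,1)$.}
\end{Remark}

\end{document}
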